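\documentclass[a4paper,10pt]{amsart}
\usepackage{times,amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dt}{\,\mathrm{d}t}
\newcommand{\eps}{\varepsilon}
\renewcommand{\rho}{\varrho}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sW}{\mathsf{W}}
\DeclareMathOperator{\Div}{div}

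\begin{document}

\title[Time derivative bounds for doubly nonlinear equations]
{Time derivative bounds and the sharp range of Lipschitz regularity for doubly nonlinear equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that bounded nonnegative weak solutions to $\partial_tu^q=\Delta_pu$ are locally Lipschitz in space and time, in every dimension, if and only if $q$ lies between $1$ and $p-1$. In this range the spatial gradient is H\"older continuous, also across free boundaries. The bound for the time derivative holds for all $p>1$ and for merely measurable, time-independent coefficients. It follows from an inequality that compares time increments at three scales.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study nonnegative weak solutions to the doubly nonlinear equation
\begin{equation}\label{PDE}
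 \partial_tu^q-\Div\big(|\nabla u|^{p-2}\nabla u\big)=0
 \quad\text{in }\Omega_T:=\Omega\times(0,T],
\end{equation}
where $p>1$, $q>0$, and $\Omega\subset\R^N$ is open. Two members of this family are known to have H\"older continuous spatial gradients in every dimension. One is the parabolic $p$-Laplace equation, $q=1$, by the theory of DiBenedetto and Friedman~\cite{DF,DB}. The other is Trudinger's equation, $q=p-1$, by the recent work of B\"ogelein, Duzaar, Gianazza, Liao, and Scheven~\cite{BDGLS-Trud}. Each has a special symmetry: constants can be added to solutions of the first, and solutions of the second can be multiplied by constants.

We show that these two equations are the endpoints of the exact range in which solutions are Lipschitz continuous in all dimensions. Set
\begin{equation}\label{def:kappa}
 \mathcal I_p:=\big[\min\{1,p-1\},\max\{1,p-1\}\big],
 \qquad
 \kappa_o:=\frac{p-1-q}{p-2},
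\end{equation}
with $\kappa_o:=0$ for the heat equation. If $q\in\mathcal I_p$, then $\kappa_o\in[0,1]$.

Our first result concerns the time derivative. It applies to the more general equation
\begin{equation}\label{PDE-a}
 \partial_tu^q-\Div\ba(x,\nabla u)=0\quad\text{in }\Omega_T,
\end{equation}
where $\ba$ is only \emph{measurable} in $x$. We assume that for some $L\ge1$, all $\xi,\xi'\in\R^N$, and all $\lambda\ge0$,
\begin{equation}\label{structure}
 \left\{
 \begin{aligned}
 &\ba(x,\lambda\xi)=\lambda^{p-1}\ba(x,\xi),\\
 &\big(\ba(x,\xi)-\ba(x,\xi')\big)\cdot(\xi-\xi')\ge L^{-1}\big(|\xi|+|\xi'|\big)^{p-2}|\xi-\xi'|^2,\\
 &\big|\ba(x,\xi)-\ba(x,\xi')\big|\le L\big(|\xi|+|\xi'|\big)^{p-2}|\xi-\xi'|.
 \end{aligned}
 \right.
\end{equation}
The estimates are stated on the intrinsic cylinders
\[
 Q_R^{(\sM)}(z_o):=B_R(x_o)\times\big(t_o-\sM^{q+1-p}R^p,t_o\big].
\]

\begin{theorem}[Time derivative estimate]\label{thm:time}
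Let $p>1$, $q\in\mathcal I_p$, and $\kappa\in[\kappa_o,1]$ with $\kappa>0$. Let $u$ be a weak solution to \eqref{PDE-a} under the assumptions \eqref{structure}, with $0\le u\le\sM$ in $Q_{2R}^{(\sM)}(z_o)\Subset\Omega_T$. Then $u^\kappa$ is Lipschitz continuous in time in $Q_R^{(\sM)}(z_o)$, and
\[
 \|\partial_tu^\kappa\|_{L^\infty(Q_R^{(\sM)}(z_o))}\le\frac{C\,\sM^{\kappa+p-1-q}}{R^p},
 \qquad C=C(N,p,q,L,\kappa).
\]
In particular, $\partial_tu$ and $\partial_tu^q$ are bounded there.
\end{theorem}

For $q=1$ the sign condition is no restriction. Thus every locally bounded weak solution to $\partial_tu=\Div(a(x)|\nabla u|^{p-2}\nabla u)$, with $p>1$ and a measurable coefficient bounded between two positive constants, has a locally bounded time derivative.

By Theorem~\ref{thm:time}, the time slices of $u$ solve an elliptic equation with bounded right-hand side. Spatial regularity can therefore be read off from the elliptic theory. We carry this out for the model equation, writing $p'=\frac p{p-1}$.

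\begin{theorem}[Gradient H\"older estimate]\label{thm:gradient}
In the setting of Theorem~\ref{thm:time}, suppose that $u$ solves \eqref{PDE}. Let $\alpha\in(0,1)$ be any exponent for which the elliptic $C^{1,\alpha}$-estimate \eqref{elliptic} holds. Then $\nabla u$ is continuous in $Q_R^{(\sM)}(z_o)$, and for $(x,t)$, $(y,s)$ in this cylinder,
\begin{equation}\label{grad-decay}
 |\nabla u(x,t)|\le\frac CR\,\sM^{\frac\kappa{p'}}u(x,t)^{1-\frac\kappa{p'}}
\end{equation}
and
\begin{equation}\label{grad-holder}
 |\nabla u(x,t)-\nabla u(y,s)|
 \le\frac{C\sM}R\bigg[\Big(\frac{|x-y|}R\Big)^\alpha+\Big(\frac{|t-s|}{\sM^{q+1-p}R^p}\Big)^{\frac\alpha{1+\alpha}}\bigg],
\end{equation}
where $C=C(N,p,q,\kappa,\alpha)$.
\end{theorem}

For $q=p-1$ this recovers the main results of \cite{BDGLS-Trud}, now with the elliptic H\"older exponent. If $N=2<p$, one may take $\alpha=\frac1{p-1}$ by \cite{ATU}. This value is optimal, because the source-type solutions behave like $c_1-c_2|x|^{p'}$ at their maximum.

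The third result shows that neither the range $\mathcal I_p$ nor the power $\kappa_o$ can be improved.

\begin{theorem}[Optimality]\label{thm:optimal}
In each of the following cases, and for every sufficiently large $N$, there is a continuous nonnegative weak solution to \eqref{PDE} in $\R^N\times(-\infty,0]$ for which the stated quantities are unbounded near $(0,0)$:
\begin{enumerate}
\item[(i)] $\partial_tu$, if $q\notin\mathcal I_p$;
\item[(ii)] $\nabla u$, if $q$ is outside the closed interval with endpoints $p-1$ and $\frac1{p-1}$;
\item[(iii)] $\partial_tu^\kappa$ and $\nabla u^{\kappa/p'}$, if $q\in\mathcal I_p$ and $0<\kappa<\kappa_o$.
\end{enumerate}
\end{theorem}

Together, the three theorems give the announced classification.

\begin{corollary}
Let $p>1$ and $q>0$. All locally bounded nonnegative weak solutions to \eqref{PDE}, in all dimensions, are locally Lipschitz continuous in $(x,t)$ if and only if
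\[
 (q-1)(q+1-p)\le0.
\]
\end{corollary}

By part (ii), Trudinger's equation is also an exact endpoint for the boundedness of the spatial gradient alone. We do not determine the other endpoint for that property; it lies between $1$ and $\frac1{p-1}$. We also make no claim about sign-changing solutions when $q\ne1$.

\subsection{Previous regularity results}

H\"older continuity of bounded solutions is known for all $q\in\mathcal I_p$; see \cite{BDL,BDLS,LS} and the references there. For the mixed degenerate and singular ranges we refer to \cite{CHSSY,Skr}.

Gradient H\"older estimates were obtained in \cite{BDGLS-23,p-Schauder} for $p-1<q<\frac{N(p-1)}{(N-p)_+}$, a range that closes up as $N\to\infty$, and in \cite{BDGLS-Trud} for $q=p-1$. Estimates that depend on a positive lower bound for $u$ are given in \cite{p-Schauder,LPS}. Weighted gradient bounds for doubly degenerate equations go back to \cite{IM}. Theorem~\ref{thm:gradient} adds the slow diffusion range $1<q<p-1$, in which free boundaries occur, and the whole fast diffusion range $p-1<q<1$, including its subcritical part.

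Less is known about the time derivative, even for $q=1$. For the Cauchy problem, bounds follow from the scaling argument of B\'enilan and Crandall~\cite{BC}, which does not apply to local solutions. Lindqvist~\cite{Li1,Li2} proved that the time derivative of a local solution to the parabolic $p$-Laplace equation exists as a locally integrable function. The closest result to Theorem~\ref{thm:time} is due to Lee, Lian, Yun, and Zhang~\cite{LLYZ}. They bound $\partial_tu$ for the degenerate $p$-Laplace equation by Bernstein's method and then use elliptic estimates on time slices, as we do in Section~\ref{sec:gradient}. Bernstein's method differentiates the equation in $x$. We are not aware of an earlier local bound for $\partial_tu$ covering all $p>1$, or covering measurable coefficients when $p\neq2$.

Singular self-similar solutions have a long history. We mention the waiting-time solutions of \cite{LOT}, the focusing solutions of \cite{AG,GV}, and the extinction profiles of \cite{King}. Our examples are of the same nature, and we use the customary phase plane reduction. The additional point is to locate their exponents for all $p$ and $q$ when $N$ is large.

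\subsection{Ideas of the proof}

A power transformation is also the starting point in \cite{BDGLS-Trud}. We choose the power for which the time derivative becomes linear. If $\kappa_o>0$, the function $v=u^{\kappa_o}/\kappa_o$ solves, in the model case,
\begin{equation}\label{intro-v}
 q\,\partial_tv=\Delta_pv+c_o\frac{|\nabla v|^p}v,
 \qquad c_o=(p-1)\frac{1-\kappa_o}{\kappa_o}.
\end{equation}
The last term is nonincreasing in $v$ exactly when $\kappa_o\le1$. In that case $\partial_tv$ formally obeys a maximum principle.

The difficulty is to localize this principle. The linearized equation carries the weight $|\nabla v|^{p-2}$, which can be very irregular. For the explicit solution $|x_1|^{p'}+ct$ of the $p$-Laplace equation it is not even locally integrable when $p\le\frac32$. We therefore do not linearize, and work with increments of finite step $h$. If $\omega$ denotes the modulus of continuity of $v$ in time, our key estimate reads, schematically,
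\begin{equation}\label{intro-three}
 \frac{\omega(h)}h\le\frac{\omega(h^{1-\eps})}{h^{1-\eps}}+C\,\frac{\omega(h^{1+\eps})}h+Ch^\eps.
\end{equation}
It improves any H\"older exponent in time. Since the first term on the right has coefficient one, it can then be iterated up to the Lipschitz bound.

To prove \eqref{intro-three}, consider the set where a difference quotient of step $h$ exceeds all those of step $H=h^{1-\eps}$. On every time interval of length $H$ the quotient must drop back. By the equation, such a rapid change costs energy at a rate of about $1/h$. On the other hand, a cutoff function lets energy enter only at a rate that is smaller by a power of $h$. Hence the measure of the set decreases by a power of $h$ each time the level is raised and the cylinder is shrunk. After finitely many steps, H\"older continuity forces the set to be empty. The use of nested level sets follows De Giorgi, but no Sobolev inequality is involved.

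\section{Notation and preliminaries}

For $z_o=(x_o,t_o)$ we write
\[
 Q_\rho(z_o):=B_\rho(x_o)\times(t_o-\rho^p,t_o],
 \qquad
 P_\rho(z_o):=B_\rho(x_o)\times(t_o-\rho,t_o],
\]
and we omit $z_o$ if it is the origin. Note that $P_1=Q_1$ and $Q_{1/2}\subset P_{1/2}$. The \emph{data} are $N,p,q,L$. We abbreviate
\[
 e(x,\xi):=\ba(x,\xi)\cdot\xi,
 \qquad
 \sd(\xi,\xi'):=\big(|\xi|+|\xi'|\big)^{p-2}|\xi-\xi'|^2.
\]
By \eqref{structure}, $L^{-1}|\xi|^p\le e(x,\xi)\le L|\xi|^p$.

\begin{definition}
A nonnegative function
\[
 u\in C\big((0,T];L^{q+1}_{\rm loc}(\Omega)\big)\cap L^p_{\rm loc}\big((0,T];W^{1,p}_{\rm loc}(\Omega)\big)
\]
is a weak solution to \eqref{PDE-a} if the equation holds in the sense of distributions.
\end{definition}

Under the hypotheses of Theorem~\ref{thm:time}, the function
\begin{equation}\label{scaling}
 (x,t)\mapsto\sM^{-1}u\big(x_o+Rx,\,t_o+\sM^{q+1-p}R^pt\big)
\end{equation}
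takes values in $[0,1]$ and solves an equation with the same data in $Q_2$.

Bounded weak solutions satisfy the usual chain rule \cite{AL,CW}: for every Lipschitz, piecewise $C^1$ function $\phi$,
\begin{equation}\label{chain}
 \partial_t\int_0^uqs^{q-1}\phi(s)\,\d s=\Div\big(\phi(u)\ba(x,\nabla u)\big)-\phi'(u)\,e(x,\nabla u)
\end{equation}
in the sense of distributions.

The next result is proved in \cite{BDL} for $q=p-1$, in \cite{BDLS} for $p>2$ and $q<p-1$, and in \cite{LS} for $p<2$ and $q>p-1$. We always use the continuous representative.

\begin{proposition}\label{prop:holder}
Let $q\in\mathcal I_p$, and let $0\le u\le1$ be a weak solution to \eqref{PDE-a} in $Q_2$. Then $u$ is H\"older continuous on every compact set $\mathcal K\subset Q_2$. The exponent depends only on the data, and the H\"older norm only on the data and $\mathcal K$.
\end{proposition}

For $q=p-1$ we also need Harnack's inequality; see \cite{Tr} or \cite[Theorem~B.1]{BDL}.

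\begin{proposition}\label{prop:harnack}
Let $q=p-1$, and let $u\ge0$ be a bounded weak solution to \eqref{PDE-a} in $Q_2$. For every $\sigma\in(0,1)$ there is a constant $C$, depending on the data and $\sigma$, such that
\[
 u\le C\,u(0,0)\quad\text{in }B_1\times(-2,-\sigma].
\]
\end{proposition}

This form follows from the local inequality by the usual chain of cylinders. No room above $t=0$ is needed, because $u$ can be continued by solving a Cauchy--Dirichlet problem with zero lateral values; compare the proof of \cite[Proposition~2.4]{BDGLS-Trud}.

We close the section with some algebraic inequalities.

\begin{lemma}\label{lem:algebra}
There is $C=C(p,L)$ such that for all $\xi,\xi'\in\R^N$, with $\sd=\sd(\xi,\xi')$,
\begin{align}
 \big(|\xi|+|\xi'|\big)^p&\le C\big(|\xi|^p+\sd\big),\label{alg1}\\
 |e(x,\xi)-e(x,\xi')|&\le C\big(\sd+|\xi|^{\frac p2}\sd^{\frac12}\big),\label{alg2}\\
 |\ba(x,\xi)-\ba(x,\xi')|&\le C\big(\sd^{\frac1{p'}}+\mathbf 1_{\{p>2\}}|\xi|^{\frac{p-2}2}\sd^{\frac12}\big).\label{alg3}
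\end{align}
Moreover, if $\xi_1,\dots,\xi_4\in\R^N$, $\Sigma:=\sum_{i=1}^3\sd(\xi_i,\xi_{i+1})$, and $0<\delta\le1$, then
\begin{equation}\label{alg4}
 \begin{aligned}
 |\ba(x,\xi_1)-\ba(x,\xi_2)|\,|\xi_3-\xi_4|&\le C\,\Sigma,\\
 |\xi_2|^{p-1}|\xi_3-\xi_4|&\le C\big(\delta|\xi_2|^p+\delta^{-1}\Sigma\big).
 \end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Let $m=|\xi|+|\xi'|$. Either $|\xi'|\le2|\xi|$ or $|\xi-\xi'|\ge\frac13m$, and \eqref{alg1} follows. By \eqref{structure}, the left-hand sides of \eqref{alg2} and \eqref{alg3} are at most $2Lm^{p/2}\sd^{1/2}$ and $Lm^{(p-2)/2}\sd^{1/2}$, respectively. Together with \eqref{alg1}, this gives \eqref{alg2}, and also \eqref{alg3} if $p>2$. If $p\le2$, we use $m^p\ge\sd$ instead.

For \eqref{alg4}, let $M=\max_i|\xi_i|$ and $D=\max_i|\xi_i-\xi_{i+1}|$. If $D\le\frac16M$, all $|\xi_i|$ are at least $\frac12M$. If $D>\frac16M$, the pair that realizes $D$ shows that $\Sigma\ge M^p/C$. In both cases
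\[
 M^{p-2}D^2\le C\Sigma,\qquad M^p\le C\big(|\xi_2|^p+\Sigma\big),\qquad|\ba(x,\xi_1)-\ba(x,\xi_2)|\le CM^{p-2}D.
\]
Since $M^{p-1}D\le\delta M^p+\delta^{-1}M^{p-2}D^2$, both claims follow.
\end{proof}

\section{The transformed equation}

In this section we derive \eqref{intro-v} for weak solutions. In particular, we check that no additional term appears on the zero set. We first fix the class of functions that results.

\begin{definition}\label{def:admissible}
Let $\alpha_o\in(0,1)$ and $\sA\ge1$. A function $v\in L^p(-1,0;W^{1,p}(B_1))$ with values in $[0,\sA]$ is \emph{admissible} if it has the following two properties.
\begin{enumerate}
\item[(a)] In the sense of distributions in $Q_1$,
\begin{equation}\label{eq:v}
 q\,\partial_tv=\Div\ba(x,\nabla v)+c(v)\,e(x,\nabla v),
\end{equation}
where either $c(v)=c_o/v$ or $c(v)\equiv c_o$, with $0\le c_o\le\sA$. The last term is read as zero where $\nabla v=0$, hence a.e.\ on $\{v=0\}$.
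\item[(b)] For all $(x,t),(y,s)\in Q_1$,
\begin{equation}\label{bounds:v}
 \begin{gathered}
 |v(x,t)-v(y,s)|\le\sA\big(|x-y|+|t-s|\big)^{\alpha_o},\\
 \iint_{Q_1}\big(1+c(v)\big)e(x,\nabla v)\dx\dt\le\sA.
 \end{gathered}
\end{equation}
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:transform}
Let $q\in\mathcal I_p$, and let $u$ be a weak solution to \eqref{PDE-a} in $Q_2$. The following functions are admissible, with $\alpha_o$ and $\sA$ depending only on the data:
\begin{enumerate}
\item[(i)] $v=u^{\kappa_o}/\kappa_o$, if $\kappa_o>0$ and $0\le u\le1$;
\item[(ii)] $v=\log u$, if $q=p-1$ and $1\le u\le4$.
\end{enumerate}
\end{lemma}

\begin{proof}
H\"older continuity follows from Proposition~\ref{prop:holder}. In case (ii), we take $\phi(s)=s^{1-p}$ on $[1,4]$ in \eqref{chain} and obtain \eqref{eq:v} with $c\equiv p-1$. The integral bound is then the standard energy estimate.

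In case (i), write $\kappa=\kappa_o$. By \eqref{def:kappa},
\begin{equation}\label{exponents}
 q-\kappa=(p-1)(1-\kappa),\qquad q+1=p(1-\kappa)+2\kappa.
\end{equation}
For $0<\lambda\le2$ we use \eqref{chain} with $\phi(s)=(\lambda-s)_+$ and test with the $p$-th power of a cutoff function. Young's inequality gives, with $\hat p:=\min\{p,2\}$,
\begin{equation}\label{small-levels}
 \iint_{Q_1\cap\{u<\lambda\}}|\nabla u|^p\dx\dt\le C\big(\lambda^p+\lambda^{q+1}\big)\le C\lambda^{p(1-\kappa)+\hat p\kappa}.
\end{equation}
Since $\hat p>1$, summation over dyadic levels yields
\begin{equation}\label{weighted-energy}
 \iint_{Q_1\cap\{u>0\}}u^{-\kappa}\big|u^{\kappa-1}\nabla u\big|^p\dx\dt\le C.
\end{equation}
Approximating $v$ by $\max\{u,\lambda\}^\kappa/\kappa$, we see that $\nabla v=u^{\kappa-1}\nabla u\,\mathbf 1_{\{u>0\}}\in L^p(Q_1)$. The integral bound in \eqref{bounds:v} follows.

Now take $\phi(s)=\max\{s,\lambda\}^{\kappa-q}$ in \eqref{chain} and let $\lambda\downarrow0$. The function under the time derivative tends to $qv$ uniformly. By \eqref{exponents} and homogeneity, the flux equals $\ba(x,\nabla v)$ on $\{u\ge\lambda\}$. Its $L^{p'}$-norm on $\{u<\lambda\}$ is at most $C\lambda^{\hat p\kappa/p'}$, by \eqref{small-levels}. Finally,
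\[
 -\phi'(u)\,e(x,\nabla u)=\frac{q-\kappa}{\kappa v}\,e(x,\nabla v)\mathbf 1_{\{u>\lambda\}},
\]
which converges in $L^1(Q_1)$ by \eqref{weighted-energy}. This proves \eqref{eq:v} with $c(v)=c_o/v$ and $c_o=(q-\kappa)/\kappa\ge0$.
\end{proof}

We shall subtract the equations at two different times. The next lemma controls the resulting lower-order term.

\begin{lemma}\label{lem:lower-order}
Let $c$ be as in Definition~\ref{def:admissible}. Let $0\le v_2<v_1\le\sA$ and $\xi_1,\xi_2\in\R^N$, with $\xi_2=0$ if $v_2=0$. Put $e_i=e(x,\xi_i)$, $\sd=\sd(\xi_1,\xi_2)$, and
\[
 \sR:=c(v_1)e_1-c(v_2)e_2,\qquad\sS:=\big(c(v_2)-c(v_1)\big)e_2\ge0.
\]
Then, for $0<w\le v_1-v_2$ and $g\in\{|\xi_1|,|\xi_2|\}$,
\begin{equation}\label{lower-order}
 |\sR+\sS|\le\tfrac12\sS+C\,\frac\sd w+C\,w\,g^p,\qquad C=C(p,L,\sA).
\end{equation}
\end{lemma}

\begin{proof}
We have $\sR+\sS=c(v_1)(e_1-e_2)$. If $c$ is constant, the claim follows from \eqref{alg2}, Young's inequality, and $w\le\sA$. If $c(v)=c_o/v$, then $\sS\ge c_o\,w\,e_2/v_1^2$ and $v_1\ge w$. Hence \eqref{alg2} gives
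\[
 c(v_1)|e_1-e_2|\le\frac{Cc_o}{v_1}\big(\sd+\sqrt{\sd\,e_2}\big)\le C\frac\sd w+C\sqrt{\frac{\sd\,\sS}w},
\]
and Young's inequality finishes the proof.
\end{proof}

\section{An inequality for time increments}

For a cylinder $U\subset Q_1$ we define
\[
 \omega(h,U):=\sup\big\{|v(x,t)-v(x,t-h)|:(x,t),(x,t-h)\in U\big\}
\]
and $\omega^*(h,U):=\sup_{0<s\le h}\omega(s,U)$. This section proves the precise form of \eqref{intro-three}.

\begin{proposition}[Three-scale inequality]\label{prop:three}
Let $\vartheta:=\frac12\min\{\frac1p,\frac1{p'}\}$. There exist $\eps\in(0,\frac14]$, $h_o\in(0,1)$, and $J\ge1$, depending only on the data, $\alpha_o$, and $\sA$, with the following property. Let $v$ be admissible, let $0<h\le h_o$, and set
\[
 \tau:=h^{1+\eps},\qquad H:=h^{1-\eps},\qquad\rho:=h^\vartheta.
\]
If $U:=P_{2\rho}(z_o)\subset Q_1$, then
\begin{equation}\label{three}
 |v(x_o,t_o)-v(x_o,t_o-h)|\le\frac hH\,\omega(H,U)+J\big(\omega^*(\tau,U)+\tau\big).
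\end{equation}
\end{proposition}

After introducing suitable level sets, we establish three estimates on them:
\begin{enumerate}
\item[(a)] a Caccioppoli inequality for the time increments;
\item[(b)] a bound for the energy of $v$ itself;
\item[(c)] a bound for the measure of the level sets in terms of these energies.
\end{enumerate}
They are combined in \S\,\ref{subsec:iteration}.

\subsection{The level sets}

We translate $z_o$ to the origin and set
\[
 K:=\frac{\omega(H,U)}H,\qquad\delta:=\omega^*(\tau,U)+\tau,\qquad\Lambda:=h^{-\eps}.
\]
Splitting an increment into steps of length at most $\tau$ gives $\omega(s,U)\le(1+s/\tau)\delta$. In particular, $K\tau\le2\delta$.

Let $n$ be a large integer and put $J:=10(n+2)$. The parameters will be fixed in the order $\eps$, $n$, $h_o$. If $h\le(J-1)\tau$, then \eqref{three} is already proved, so we assume $h>(J-1)\tau$. We take $h_o$ so small that
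\begin{equation}\label{h-small}
 \delta\le1,\qquad4H\le\frac\rho{2n}.
\end{equation}

In this section, $X\lesssim Y$ means that $X\le C_n\Lambda^\ell\,Y$. Here $\ell$ depends only on the data and $\sA$, while $C_n$ may depend also on $n$. It is essential that $\ell$ is independent of $n$ and $\eps$.

Fix one of the two signs, and define
\[
 w(x,t,s):=\pm\big(v(x,t)-v(x,t-s)\big)-Ks.
\]
We must show that $w(0,0,h)\le J\delta$. For $0\le j\le n$, let $\rho_j:=\rho(1-\frac j{2n})$, $\lambda_j:=10(j+1)\delta$, and
\[
 \mathcal P_j:=P_{\rho_j}\times\big\{s:|s-h|\le(n+1-j)\tau\big\},
 \qquad
 E_j:=\mathcal P_j\cap\{w>\lambda_j\}.
\]
The sets $E_j$ decrease. On $\mathcal P_0$ we have $\frac12h\le s\le2h$ and $|w|\le7\Lambda\delta$. By \eqref{h-small}, every point at which $v$ is evaluated below lies in $U$. We choose smooth functions $0\le\eta_j\le1$ that equal $1$ on $P_{\rho_{j+1}}$, vanish near the parabolic boundary of $P_{\rho_j}$, and satisfy $|\nabla\eta_j|+|\partial_t\eta_j|\le Cn/\rho$.

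We regard the following quantities as functions of $(x,t,s)$:
\[
 g:=|\nabla v(x,t)|,\qquad\sd:=\sd\big(\nabla v(x,t),\nabla v(x,t-s)\big),
\]
\[
 \bB:=\pm\big(\ba(x,\nabla v(x,t))-\ba(x,\nabla v(x,t-s))\big).
\]
For each fixed $s$, equation \eqref{eq:v} gives
\begin{equation}\label{eq:w}
 q\,\partial_tw=\Div\bB+\sR,\qquad\bB\cdot\nabla w\ge L^{-1}\sd,
\end{equation}
where $\sR\in L^1$ is the corresponding difference of the lower-order terms. On $\{w>0\}$ we apply Lemma~\ref{lem:lower-order}, with $v_1$ the larger and $v_2$ the smaller of $v(x,t)$ and $v(x,t-s)$. This defines $\sS\ge0$ there, and \eqref{lower-order} holds.

Set
\[
 W:=\frac\sd{\delta^2}+\frac\sS\delta+g^p+\frac1h.
\]
With all integrals taken in $(x,t,s)$, we define
\[
 \sD_j:=\int_{E_j}\Big(\frac\sd{\delta^2}+\frac\sS\delta\Big),\qquad
 \sG_j:=\int_{E_j}g^p,\qquad
 \sW_j:=\int_{E_j}W=\sD_j+\sG_j+\frac{|E_j|}h.
\]

The terms produced by the cutoff functions are small compared with $W$:
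\begin{equation}\label{cutoff-small}
 \frac1\rho+\frac{g^{p-1}}\rho+\frac{|\bB|}{\delta\rho}\lesssim\rho\,W\qquad\text{on }E_0.
\end{equation}
Indeed, $W\ge1/h$ implies $1+g^{p-1}\le2W^{1/p'}\le2h^{1/p}W\le2\rho^2W$. By \eqref{alg3},
\[
 \frac{|\bB|}\delta\le C\big(\delta^{1-\frac2p}+1\big)W^{\frac1{p'}}\le C\big(\delta^{1-\frac2p}+1\big)h^{\frac1p}W.
\]
If $p\ge2$, we use $\delta\le1$. If $p<2$, we use $\delta\ge h/\Lambda$, which gives $\delta^{1-2/p}h^{1/p}\le\Lambda h^{1/p'}\le\Lambda\rho^2$. This proves \eqref{cutoff-small}.

\subsection{A Caccioppoli inequality}

We claim that
\begin{equation}\label{step-a}
 \sD_{j+1}\lesssim\rho\,\sW_j+\sG_j.
\end{equation}
Let $\psi(w):=\delta^{-k}(w-\lambda_j)_+^k$ with $k\ge2$, and let $\Psi$ be the primitive of $\psi$ that vanishes at $\lambda_j$. We test \eqref{eq:w} with $\eta_j\psi(w)/\delta$. Since $w$ is continuous and $\sR\in L^1$, this is justified by Steklov averages.

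We have $\psi(w)/w\le\psi'(w)/k$. Hence we can fix $k=k(p,L,\sA)$ so large that the term $C\sd/w$ from \eqref{lower-order} is absorbed by the diffusion term. The term $\frac12\sS$ is absorbed by $\sS$. We drop the nonnegative contribution at the top time and integrate in $s$ to obtain
\[
 \int_{E_j}\eta_j\,\frac{\sd\,\psi'(w)+\sS\,\psi(w)}\delta
 \le C\int_{E_j}\Big[|\partial_t\eta_j|\frac{\Psi(w)}\delta+\frac{|\bB|}\delta|\nabla\eta_j|\,\psi(w)+\frac w\delta\,g^p\psi(w)\Big].
\]
On $E_{j+1}$ we have $\eta_j=1$, $\psi\ge1$, and $\psi'\ge1/\delta$. Thus the left-hand side is at least $\sD_{j+1}$. On $E_j$ we have $\psi+\Psi/\delta+w/\delta\lesssim1$. Therefore \eqref{step-a} follows from \eqref{cutoff-small}.

\subsection{Averaging in time}

The two remaining estimates require a cutoff function for the level sets that is Lipschitz in time. For $a,b\in[0,\tau]$, let
\[
 T_{a,b}(x,t,s):=(x,\,t-a,\,s-a+b),\qquad f_{a,b}:=f\circ T_{a,b}.
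\]
This translation replaces the pair of times $(t,t-s)$ by $(t-a,t-s-b)$. It maps $\mathcal P_{j+1}$ into $\mathcal P_j$. By the definition of $\delta$ and since $K\tau\le2\delta$,
\begin{equation}\label{persistence}
 |w_{a,a}-w|\le2\delta,\qquad|w_{a,b}-w|\le4\delta.
\end{equation}

Fix $0\le\varphi\in C_0^\infty(0,1)$ with integral one, and set
\[
 \bar f:=\frac1\tau\int_0^\tau\varphi\Big(\frac a\tau\Big)f_{a,a}\,\d a.
\]
This is a mollification in $t$ for fixed $s$. Using \eqref{persistence} and $\int\varphi'=0$, we find
\begin{equation}\label{mollified}
 |\bar w-w|\le2\delta,\qquad
 |\partial_t\bar w|\le\frac{C\delta}\tau,\qquad
 |\nabla\bar w|+\tau|\nabla\partial_t\bar w|\le C\fint_0^\tau|\nabla w_{b,b}|\,\d b.
\end{equation}
On $\mathcal P_{j+1}$ we define
\[
 \zeta:=\eta_{j+1}\min\Big\{1,\frac{(\bar w-\lambda_{j+1})_+}\delta\Big\},
 \qquad
 F_j:=\mathcal P_{j+1}\cap\{\bar w\ge\lambda_{j+1}\}.
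\]
Then $\zeta=1$ on $E_{j+2}$, $\zeta=0$ outside $F_j$, and
\begin{equation}\label{zeta}
 |\partial_t\zeta|\lesssim\frac1h,\qquad|\nabla\zeta|\lesssim\frac1\rho+\frac1\delta\fint_0^\tau|\nabla w_{b,b}|\,\d b.
\end{equation}
On $F_j$ we have $w_{a,b}\ge\lambda_{j+1}-6\delta>\lambda_j$. Hence $T_{a,b}F_j\subset E_j$, and
\begin{equation}\label{transfer}
 \int_{F_j}f_{a,b}\le\int_{E_j}f\qquad\text{for all }f\ge0\text{ and }a,b\in[0,\tau].
\end{equation}

Finally, we apply \eqref{alg4} to the values of $\nabla v(x,\cdot)$ at the times $t-s-a$, $t-a$, $t-s-b$, $t-b$, in this order. On $F_j$ this gives
\begin{equation}\label{four}
 \begin{aligned}
 |\bB_{a,a}|\,|\nabla w_{b,b}|&\le C\big(\sd_{a,a}+\sd_{a,b}+\sd_{b,b}\big),\\
 g_{a,a}^{p-1}|\nabla w_{b,b}|&\le C\delta\big(W_{a,a}+W_{a,b}+W_{b,b}\big).
 \end{aligned}
\end{equation}
The mixed term $\sd_{a,b}$ is the reason for treating the step $s$ as a variable.

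\subsection{The energy on the level sets}

We claim that
\begin{equation}\label{step-b}
 \sG_{j+2}\lesssim\rho^{\alpha_o}\sW_j.
\end{equation}
Let $m:=\sup_{P_\rho}v$, so that $0\le m-v\le C\rho^{\alpha_o}$ in $P_\rho$. For fixed $s$ we test \eqref{eq:v} with $(m-v)\zeta\ge0$. The lower-order term and the contribution at the top time have a favorable sign. After integration in $s$ we obtain
\[
 \int_{F_j}e(x,\nabla v)\,\zeta\le\frac q2\int_{F_j}(m-v)^2|\partial_t\zeta|+L\int_{F_j}(m-v)\,g^{p-1}|\nabla\zeta|.
\]
By \eqref{zeta}, it follows that
\[
 \sG_{j+2}\lesssim\rho^{\alpha_o}\fint_0^\tau\int_{F_j}\Big[\frac1h+\frac{g^{p-1}}\rho+\frac{g^{p-1}|\nabla w_{b,b}|}\delta\Big]\,\d b.
\]
We estimate the second term by \eqref{cutoff-small}, and the third by \eqref{four} with $a=0$. Then \eqref{transfer} gives \eqref{step-b}.

\subsection{The measure of the level sets}

We claim that
\begin{equation}\label{step-c}
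 \frac{|E_{j+3}|}h\lesssim\sD_j+\sG_j+\rho\,\sW_j.
\end{equation}
Mollifying \eqref{eq:w} gives $q\,\partial_t\bar w=\Div\bar\bB+\bar\sR$ for each fixed $t$ and $s$. We test this equation with the bounded function $\zeta\,\partial_t\bar w$. By \eqref{mollified} and \eqref{zeta},
\[
 \int_{F_j}\zeta|\partial_t\bar w|^2
 \lesssim\frac1\tau\fint_0^\tau\!\fint_0^\tau\!\int_{F_j}
 \Big[|\bB_{a,a}||\nabla w_{b,b}|+\frac\delta\rho|\bB_{a,a}|+\delta|\sR_{a,a}|\Big]\,\d a\,\d b.
\]
On $E_j$ we have $\delta\le w\le7\Lambda\delta$, so \eqref{lower-order} yields $\delta|\sR|\lesssim\sd+\delta\sS+\delta^2g^p$. For the first two terms we use \eqref{four} and \eqref{cutoff-small}. In view of \eqref{transfer}, we arrive at
\begin{equation}\label{time-energy}
 \int_{F_j}\zeta|\partial_t\bar w|^2\lesssim\frac{\delta^2}\tau\big(\sD_j+\sG_j+\rho\,\sW_j\big).
\end{equation}

We now use the choice of $K$. The identity
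\[
 \int_{t-H}^t\big(v(x,t')-v(x,t'-s)\big)\,\d t'=\int_{t-s}^t\big(v(x,t')-v(x,t'-H)\big)\,\d t'
\]
shows that $w$, and hence $\bar w$, has nonpositive mean over every time interval of length $H$.

Let $(x,t,s)\in E_{j+3}$. Then $\bar w(x,t,s)\ge\lambda_{j+1}+2\delta$, whereas $\bar w(x,t',s)\le0$ for some $t'\in[t-H,t]$. By \eqref{h-small}, $\eta_{j+1}=1$ on $\{x\}\times[t-H,t]$. Consequently $\bar w$ rises by at least $\delta$ within the set where $\zeta=1$, and the Cauchy--Schwarz inequality gives
\[
 \delta^2\le H\int_{t-H}^t\big(\zeta|\partial_t\bar w|^2\big)(x,t',s)\,\d t'.
\]
Integrating over $E_{j+3}$, we get
\[
 \delta^2|E_{j+3}|\le H^2\int_{F_j}\zeta|\partial_t\bar w|^2.
\]
Since $H^2/\tau=\Lambda^3h$, this and \eqref{time-energy} prove \eqref{step-c}.

\subsection{The iteration}\label{subsec:iteration}

\begin{proof}[\textbf{\upshape Proof of Proposition~\ref{prop:three}}]
We apply \eqref{step-b} at index $j$, then \eqref{step-a} at index $j+2$, and then \eqref{step-c} at index $j+3$. All quantities are nonincreasing in $j$, so we obtain
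\[
 \sW_{j+6}\le C_n\Lambda^\ell\rho^{\alpha_o}\sW_j=C_nh^{\alpha_o\vartheta-\ell\eps}\,\sW_j
 \qquad\text{for }0\le j\le n-6,
\]
with $\ell\ge1$ independent of $n$ and $\eps$. We fix $\eps:=\alpha_o\vartheta/(4\ell)$. Next we fix a multiple $n$ of $6$ such that
\[
 \frac{n\alpha_o\vartheta}{12}\ge\frac{2N}{\alpha_o}+9.
\]
If $h_o$ is small, then $\sW_{j+6}\le h^{\alpha_o\vartheta/2}\sW_j$. Moreover, \eqref{bounds:v}, the inequality $\sS\le c(v_2)e_2$, and $\delta\ge h^2$ give $\sW_0\le Ch^{-4}$. Therefore
\begin{equation}\label{En-small}
 |E_n|\le\sW_n\le Ch^{\frac{2N}{\alpha_o}+5}.
\end{equation}

Suppose that $w(0,0,h)>J\delta=\lambda_n+10\delta$. For $|x|<(h^2/\sA)^{1/\alpha_o}$, H\"older continuity gives $w(x,0,h)>\lambda_n+8\delta$. By \eqref{persistence}, $T_{a,b}(x,0,h)\in E_n$ for all such $x$ and all $a,b\in[0,\tau]$. Hence
\[
 |E_n|\ge C^{-1}h^{\frac{2N}{\alpha_o}}\tau^2\ge C^{-1}h^{\frac{2N}{\alpha_o}+4}.
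\]
For small $h_o$ this contradicts \eqref{En-small}. Thus $w(0,0,h)\le J\delta$ for both signs, which is \eqref{three}.
\end{proof}

\section{Proof of Theorem~\ref{thm:time}}

\subsection{Lipschitz continuity in time}

We first iterate the three-scale inequality.

\begin{proposition}\label{prop:lip}
Every admissible function satisfies $\omega(h,P_{1/2})\le Ch$ for all $h>0$, where $C$ depends only on the data, $\alpha_o$, and $\sA$.
\end{proposition}

\begin{proof}
\textbf{Step 1: Improving the H\"older exponent.}
Suppose that $\omega(h,P_r)\le Ch^\gamma$ for all $h$, with some $\gamma\in(0,1)$ and $r\le1$. Let $r'<r$. If $h\le h_o$ and $2h^\vartheta\le r-r'$, then \eqref{three} gives
\[
 \omega(h,P_{r'})\le C\big(h^{\eps+\gamma(1-\eps)}+h^{\gamma(1+\eps)}\big)\le Ch^{\gamma'},
 \qquad\gamma':=\gamma+\eps\min\{\gamma,1-\gamma\}.
\]
For larger $h$ the same bound holds because $v$ is bounded. Starting from $\gamma=\alpha_o$, the exponents increase to $1$. After finitely many steps we reach $\gamma(1+\eps)\ge1+\frac\eps2$ on $P_{3/4}$. Therefore
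\begin{equation}\label{small-scale}
 \omega^*\big(h^{1+\eps},P_{3/4}\big)+h^{1+\eps}\le Ch^{1+\frac\eps2}\qquad\text{for }0<h\le1.
\end{equation}

\noindent\textbf{Step 2: The exponent one.}
Choose $h_1\le h_o$ such that $h_1^{-\eps}\ge2$ and $2\sum_{i\ge0}(2^{-i}h_1)^\vartheta\le\frac14$. By \eqref{three} and \eqref{small-scale},
\[
 \frac{\omega(h,P_r)}h\le\frac{\omega\big(h^{1-\eps},P_{r+2h^\vartheta}\big)}{h^{1-\eps}}+Ch^{\frac\eps2}
\]
whenever $h\le h_1$ and $r+2h^\vartheta\le\frac34$. We start with $r=\frac12$ and repeat until the step exceeds $h_1$. The step at least doubles each time. Hence the radii stay below $\frac34$, and the error terms are dominated by a geometric series. The last quotient is at most $\sA/h_1$.
\end{proof}

\subsection{Returning to the original equation}

\begin{proof}[\textbf{\upshape Proof of Theorem~\ref{thm:time}}]
By \eqref{scaling} we may assume that $0\le u\le1$ in $Q_2$. We prove that
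\begin{equation}\label{normalized}
 |\partial_tu^\kappa|\le C\qquad\text{in }Q_{3/2}.
\end{equation}
The bounds for $\partial_tu$ and $\partial_tu^q$ then follow by taking $\kappa=\min\{1,q\}$, which is allowed by \eqref{exponents}. Let $z_o\in Q_{3/2}$, so that $Q_{1/2}(z_o)\subset Q_2$.

\smallskip
\noindent\textbf{Case 1: $\kappa_o>0$.}
We rescale $Q_{1/2}(z_o)$ to $Q_2$ and apply Lemma~\ref{lem:transform}\,(i) and Proposition~\ref{prop:lip}. This gives \eqref{normalized} for $\kappa=\kappa_o$. Since $u\le1$, it holds for all larger $\kappa$ as well.

\smallskip
\noindent\textbf{Case 2: $q=p-1$.}
Let $M(r):=\sup_{Q_r(z_o)}u$ for $r\le\frac12$. For $(x,t)\in Q_r(z_o)$, $r\le\frac14$, and $\sigma\in(0,1)$, Propositions~\ref{prop:holder} and~\ref{prop:harnack} give, after scaling,
\[
 u(x,t)\le u(x,t-\sigma r^p)+C\sigma^{\alpha_o}M(2r)\le C_\sigma u(z_o)+C\sigma^{\alpha_o}M(2r).
\]
We choose $\sigma$ with $C\sigma^{\alpha_o}\le2^{-p/\kappa}$ and iterate. This yields
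\[
 M(r)\le C\big(u(z_o)+r^{\frac p\kappa}\big)\qquad\text{for }0<r\le\tfrac12.
\]
Suppose that $u(z_o)>0$ and take $r=\frac12u(z_o)^{\kappa/p}$. Then $M(r)\le Cu(z_o)$. By Proposition~\ref{prop:holder}, there is $\theta>0$, depending only on the data and $\kappa$, such that
\[
 1\le\frac{2u}{u(z_o)}\le4\qquad\text{in }Q_{\theta r}(z_o).
\]
We rescale this cylinder to $Q_2$ and apply Lemma~\ref{lem:transform}\,(ii) and Proposition~\ref{prop:lip}. For all small $h>0$ we obtain
\[
 \big|\log u(x_o,t_o)-\log u(x_o,t_o-h)\big|\le\frac{Ch}{r^p}\le\frac{Ch}{u(z_o)^\kappa}.
\]
Thus the left Dini derivatives of $t\mapsto u^\kappa(x_o,t)$ are bounded by $C$ wherever $u>0$. This function is continuous, so it is Lipschitz with constant $C$ on the closure of each interval of positivity. It vanishes elsewhere, and \eqref{normalized} follows.
\end{proof}

\section{\texorpdfstring{$C^{1,\alpha}$}{C1alpha}-estimates}\label{sec:gradient}

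We recall two facts about bounded weak solutions to $\Delta_pw=f$ in $B_1$, with $f\in L^\infty(B_1)$. By \cite{DB83,To}, there are $\alpha\in(0,1)$ and $C$, depending only on $N$ and $p$, such that
\begin{equation}\label{elliptic}
 \|w\|_{C^{1,\alpha}(B_{1/2})}\le C\Big(\|w\|_{L^\infty(B_1)}+\|f\|_{L^\infty(B_1)}^{\frac1{p-1}}\Big).
\end{equation}
If $w\ge0$, Harnack's inequality \cite{Se} states that
\begin{equation}\label{elliptic-harnack}
 \sup_{B_{1/2}}w\le C\Big(w(0)+\|f\|_{L^\infty(B_1)}^{\frac1{p-1}}\Big).
\end{equation}

\begin{proof}[\textbf{\upshape Proof of Theorem~\ref{thm:gradient}}]
By \eqref{scaling} we may again assume that $0\le u\le1$ in $Q_2$.

\smallskip
\noindent\textbf{Step 1: Reduction to an elliptic equation.}
We use \eqref{normalized} with the exponent $\kappa':=\kappa_o$ if $\kappa_o>0$, and with $\kappa':=\kappa\min\{1,p-1\}$ if $\kappa_o=0$. In both cases $q-\kappa'\ge(p-1)(1-\kappa)\ge0$. Hence, for a.e.\ $t\in(-1,0)$, the function $u(\cdot,t)$ is a weak solution to
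\begin{equation}\label{slice}
 \Delta_pu=f\quad\text{in }B_{3/2},\qquad|f|=|\partial_tu^q|\le Cu^{(p-1)(1-\kappa)}.
\end{equation}
By \eqref{elliptic}, $\|u(\cdot,t)\|_{C^{1,\alpha}(B_{5/4})}\le C$. Since $u$ is continuous, this bound extends to every $t\in(-1,0]$. Taylor's formula and the bound for $\partial_tu$ now give
\[
 |\nabla u(x,t)-\nabla u(x,s)|\le C\Big(\frac{|t-s|}r+r^\alpha\Big)\qquad\text{for }x\in B_1,\ 0<r\le\tfrac14.
\]
The choice $r=\frac14|t-s|^{1/(1+\alpha)}$ proves \eqref{grad-holder}.

\smallskip
\noindent\textbf{Step 2: Decay near the zero set.}
We argue as for dead-core problems; compare \cite{Te}. Fix $x_o\in B_1$ and a time $t$ for which \eqref{slice} holds. Let $u_o:=u(x_o,t)$, $m(r):=\sup_{B_r(x_o)}u(\cdot,t)$, and $\gamma:=p'/\kappa$. By \eqref{elliptic-harnack} and Young's inequality, for $r\le\frac14$,
\[
 m(r)\le C\big(u_o+r^{p'}m(2r)^{1-\kappa}\big)\le2^{-\gamma-1}m(2r)+C\big(u_o+r^\gamma\big).
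\]
Iteration yields $m(r)\le C(u_o+r^\gamma)$. By \eqref{elliptic},
\[
 |\nabla u(x_o,t)|\le\frac Cr\big(m(r)+r^{p'}m(r)^{1-\kappa}\big)\le\frac Cr\big(u_o+r^\gamma\big).
\]
We take $r=\frac14u_o^{1/\gamma}$ if $u_o>0$, and let $r\downarrow0$ otherwise. This proves \eqref{grad-decay} for a.e.\ $t$, and by continuity for all $t$.
\end{proof}

\section{Proof of Theorem~\ref{thm:optimal}}

In all three cases of the theorem, $q\ne p-1$. We look for solutions of the form
\begin{equation}\label{ansatz}
 u(x,t)=(-t)^\mu G\big(|x|(-t)^{-\beta}\big),\qquad\beta:=\frac{1+\mu(p-1-q)}p.
\end{equation}
The profile $G=G(r)$ has to satisfy
\begin{equation}\label{profile}
 r^{1-N}\big(r^{N-1}|G'|^{p-2}G'\big)'=q\,G^{q-1}\big(\beta rG'-\mu G\big).
\end{equation}

\begin{proposition}\label{prop:selfsimilar}
Let $q\ne p-1$, and suppose that
\[
 \mu>\mu_o:=\max\Big\{0,\frac{p-2}{p-1-q}\Big\},\qquad\beta>0.
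\]
For every sufficiently large $N$ there is a profile $G$ such that \eqref{ansatz} extends to a continuous nonnegative weak solution to \eqref{PDE} in $\R^N\times(-\infty,0]$. Moreover, $G$, $G'$, and $\beta rG'-\mu G$ are all nonzero at some $r_o>0$.
\end{proposition}

\begin{proof}
\textbf{Step 1: The phase plane.}
Let $\nu:=\operatorname{sign}(q+1-p)$, $d:=|q+1-p|$, and $P_*:=p/d$. Introduce
\[
 P:=-\nu\,\frac{rG'}G,\qquad X:=P^{p-1},\qquad Y:=q\,r^pG^{q+1-p}.
\]
Where $G$ and $P$ are positive, \eqref{profile} is equivalent to
\begin{equation}\label{system}
 r\frac{\d X}{\d r}=Y(\beta P+\nu\mu)-X\big(N-p-\nu(p-1)P\big),
 \qquad
 r\frac{\d Y}{\d r}=d\,Y(P_*-P).
\end{equation}
Write $Y=Ne^{\nu Z}$, and let a dot denote differentiation with respect to $\nu\log r$. Then
\[
 \dot X=N\,\Xi(P,Z)+X\big(\nu p+(p-1)P\big),\qquad\dot Z=d\,(P_*-P),
\]
where $\Xi:=\nu\big[e^{\nu Z}(\beta P+\nu\mu)-P^{p-1}\big]$ does not depend on $N$.

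Set $P_o:=0$ if $\nu=1$, and $P_o:=\mu/\beta$ if $\nu=-1$. In both cases $P_o<P_*$. For $P>P_o$, the function $\Xi$ is strictly increasing in $Z$ and vanishes at
\[
 Z_o(P):=\nu\log\frac{P^{p-1}}{\beta P+\nu\mu}.
\]
The derivative $Z_o'$ has the sign of the affine function $\nu(p-2)\beta P+(p-1)\mu$. This function is positive at $P_o$. At $P_*$ it equals $\mu-\frac{p-2}{p-1-q}$, which is positive by assumption. Hence $Z_o$ is strictly increasing on $(P_o,P_2]$ for some $P_2>P_*$.

\smallskip
\noindent\textbf{Step 2: An invariant region.}
Choose $P_1\in(P_*,P_2)$ and numbers $Z_o(P_1)<Z_1<Z_2<Z_o(P_2)$. Define
\[
 \mathcal R:=\Big\{P_o\le P\le P_2,\quad Z\le Z_1+(Z_2-Z_1)\min\big\{X/P_1^{p-1},1\big\}\Big\}.
\]
For large $N$, the field $(\dot X,\dot Z)$ points strictly into $\mathcal R$ along each of its four sides:
\begin{itemize}
\item on $\{P=P_o\}$ we have $\dot X>0$ as soon as $N>p$;
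\item on the slanted side, $\Xi$ has a positive lower bound and $\dot Z\le p$, so the term $N\Xi$ dominates;
\item on the top side, $P\ge P_1>P_*$, and hence $\dot Z<0$;
\item on $\{P=P_2\}$ we have $\Xi\le\Xi(P_2,Z_2)<0$, and hence $\dot X<0$.
\end{itemize}
We fix such an $N>p$. Since $\dot Z$ is bounded in $\mathcal R$, an orbit that meets $\mathcal R$ exists and stays in $\mathcal R$ for all larger values of $\nu\log r$.

\smallskip
\noindent\textbf{Step 3: The case $q>p-1$.}
With $G(0)=1$ and $G'(0)=0$, a decreasing solution to \eqref{profile} is given by
\[
 G(r)=1-\int_0^rs^{\frac1{p-1}}\Big[(q\mu+N\beta)\int_0^1\theta^{N-1}G(\theta s)^q\,\d\theta-\beta G(s)^q\Big]^{\frac1{p-1}}\d s.
\]
For $G\equiv1$ the bracket equals $q\mu/N>0$. Hence this equation has a solution for small $r$ by the contraction principle. As $r\downarrow0$ we have $P\downarrow0$ and $Z\to-\infty$, so the orbit starts in $\mathcal R$. By Step~2, $0<P\le P_2$ for all $r>0$. Thus $G$ is positive and decreasing on $[0,\infty)$, and $0<u\le(-t)^\mu$. We set $u(\cdot,0):=0$. Every $r_o>0$ has the required property.

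\smallskip
\noindent\textbf{Step 4: The case $q<p-1$.}
Now the first equation in \eqref{system} reads
\[
 r\frac{\d X}{\d r}=\beta Y(P-P_o)-X\big(N-p+(p-1)P\big).
\]
Choose $b$ with $\beta b>P_2^{p-1}(N+pP_2)$. For large $Y_o$, the set
\[
 \mathcal F:=\big\{Y\ge Y_o,\ P_o\le P\le P_o+b/Y\big\}
\]
lies in $\mathcal R\cap\{P\le\frac12(P_o+P_*)\}$. In $\mathcal F$, the variable $Y$ grows at least like a positive power of $r$. On the side $P=P_o$ the variable $P$ strictly decreases with $r$, and on the side $P=P_o+b/Y$ it strictly increases. Thus orbits leave $\mathcal F$ transversally through both sides. Since the segment $\mathcal F\cap\{Y=Y_o\}$ is connected, some orbit starting on it stays in $\mathcal F$ for all larger $r$. By Step~2, it stays in $\mathcal R$ for all smaller $r>0$.

This orbit defines a positive solution $G$ to \eqref{profile} on $(0,\infty)$ with $P_o<rG'/G\le P_2$. In $\mathcal F$ the integral $\int^\infty(P-P_o)\frac{\d r}r$ converges. Hence $G(r)r^{-\mu/\beta}$ increases to a finite limit $c$. It follows that $u\le c|x|^{\mu/\beta}$, and that $u$ extends continuously to $t=0$ with $u(x,0)=c|x|^{\mu/\beta}$. Moreover, $|\nabla u|\le C|x|^{\mu/\beta-1}$ and $N>p$. Therefore $\nabla u\in L^p_{\rm loc}$, and the flux through small spheres around $x=0$ tends to zero. So the equation holds across $x=0$. Again every $r_o>0$ has the required property.

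In both cases $u$ is a weak solution for $t<0$ that is continuous up to $t=0$. The energy estimate then gives $\nabla u\in L^p_{\rm loc}$ up to $t=0$.
\end{proof}

\begin{proof}[\textbf{\upshape Proof of Theorem~\ref{thm:optimal}}]
At $\mu=\mu_o$ we have $\beta=\frac1p$ if $\mu_o=0$, and $\beta=\frac1{p'}$ if $\mu_o>0$. Hence Proposition~\ref{prop:selfsimilar} applies to every $\mu$ slightly larger than $\mu_o$. Along $|x|=r_o(-t)^\beta$ we have, for each $\lambda>0$,
\[
 |\partial_tu^\lambda|=c_1(-t)^{\lambda\mu-1},\qquad|\nabla u^\lambda|=c_2(-t)^{\lambda\mu-\beta},\qquad c_1,c_2>0.
\]
It suffices to check that the relevant exponent is negative at $\mu=\mu_o$.

If $\mu_o=0$, both exponents are negative for every $\lambda$. Otherwise $\mu_o=1/\kappa_o$ with $\kappa_o>0$. Then the first exponent is negative if $\lambda<\kappa_o$, and the second if $\lambda<\kappa_o/p'$. This proves (iii). Finally, $\kappa_o$ is an affine function of $q$, with values $0$, $1$, and $p'$ at $q=p-1$, $q=1$, and $q=\frac1{p-1}$. Hence $\kappa_o>1$ in case (i) and $\kappa_o>p'$ in case (ii). In both cases we may take $\lambda=1$.
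\end{proof}

\end{document}
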